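\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\I}{\mathbb{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tq}{\widetilde{\mathfrak{q}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\BV}{\mathfrak{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PB}{\mathrm{PB}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\qdim}{qdim}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\tr}{tr}
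\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Conf}{Conf}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The Kac--Wakimoto conjecture for small quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Vay attached a degree of atypicality to the simple modules over the Drinfeld double of a finite-dimensional Nichols algebra of diagonal type. We show that it governs their tensor properties as the Kac--Wakimoto conjecture predicts for Lie superalgebras. A simple module has non-zero quantum dimension if and only if it is as atypical as the trivial module, and the dimension is then a rational multiple of a Weyl-type product. We also prove the generalized conjecture of Geer, Kujawa and Patureau-Mirand in this setting, and show that the tensor ideal generated by a simple module contains its entire block. The proofs treat all types and all roots of unity at once. They rest on the Hodge theory of braid group representations and use no character formula.
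\end{abstract}

\maketitle

\section{Introduction}

A finite-dimensional simple module over a basic classical Lie superalgebra has a degree of atypicality, which is bounded by the defect of the superalgebra. Kac and Wakimoto \cite[Conjecture 3.1]{KW} conjectured that the bound is attained exactly by the modules of non-zero superdimension. Geer, Kujawa and Patureau-Mirand \cite[Conjecture 6.3.2]{GKP1} extended the conjecture to every degree of atypicality by means of tensor ideals and modified traces. The vanishing half of the original conjecture is due to Duflo and Serganova \cite{DS}. The non-vanishing half and the generalization were established for $\mathfrak{gl}(m|n)$ and $\mathfrak{osp}(m|2n)$ by Serganova \cite{Se} and Kujawa \cite{Ku}, using a detailed knowledge of the blocks in each type.

The Drinfeld doubles of finite-dimensional Nichols algebras of diagonal type form a family of small quantum groups which includes those of Cartan and super type, together with many exceptional members \cite{AA}. Vay \cite{V} proved a linkage principle for all of them, following \cite{AJS}. He introduced a degree of atypicality, and described the simple modules for which it is $0$ or $1$. This leaves open what atypicality means for a general simple module. Here we prove that both Kac--Wakimoto conjectures hold for the whole family.

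\subsection{Main results}

Let $\fq=(q_{ij})_{i,j\in\I}$ be a matrix of complex roots of unity whose Nichols algebra $\BV_\fq$ is finite-dimensional. Let $u_\fq$ be the Drinfeld double of $\BV_\fq\#\CC\Gamma$, with $\Gamma$ a finite quotient of $\Z^\I$, as in \cite{V}. We regard $\fq$ as a bicharacter of $\Z^\I=\bigoplus_i\Z\alpha_i$. We write $\Delta_+^\fq$ for the set of positive roots, $q_\beta=\fq(\beta,\beta)$ and $b(\beta)=\ord q_\beta$. Let $\rho$ be the character of $\Z^\I$ with $\rho(\alpha_i)=q_{ii}$.

A simple module $L=L(\pi)$ is determined by a character $\pi$ of the torus $u_\fq^0$, which is generated by elements $K_\alpha,L_\alpha$, $\alpha\in\Z^\I$. We attach to it the character $x(\alpha)=\rho(\alpha)\pi(K_\alpha L_\alpha^{-1})$ of $\Z^\I$. A root $\beta$ is \emph{atypical} for $x$ if
\[
x(\beta)^{b(\beta)}=1\neq x(\beta).
\]
The \emph{degree of atypicality} $\at(L)=\at(x)$ is the number of atypical positive roots \cite[\S8.1]{V}. We define the \emph{defect} $\df(\fq)=\at(\rho)$ to be the degree of atypicality of the trivial module. Grading $L$ so that its highest weight vector has degree $0$, we set
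\[
\qdim L=\sum_{\alpha\in\Z^\I}\rho(\alpha)\dim L_{-\alpha},
\qquad
D(x)=\frac{\prod_{\beta\in\Delta_+^\fq,\ x(\beta)\neq1}\bigl(1-x(\beta)\bigr)}
{\prod_{\beta\in\Delta_+^\fq,\ x(\beta)^{b(\beta)}\neq1}\bigl(1-x(\beta)^{b(\beta)}\bigr)}.
\]
The first number is the quantum dimension of $L$, up to a root of unity.

\begin{theorem}[Kac--Wakimoto conjecture]\label{thm:KW}
Every simple $u_\fq$-module $L$ satisfies $\at(L)\leq\df(\fq)$, and
\[
\qdim L\neq0\quad\Longleftrightarrow\quad\at(L)=\df(\fq).
\]
In this case $\qdim L=r\,D(x)/D(\rho)$ for some $r\in\Q^\times$.
\end{theorem}

The remaining results are stated in the pivotal category $\cC$ of weight modules of \S\ref{subsec:category}, which contains a graded lift of every simple $u_\fq$-module. For $L\in\cC$, the \emph{tensor ideal} $\cI_L$ consists of the direct summands of the modules $L\ot X$, $X\in\cC$.

\begin{theorem}[Generalized Kac--Wakimoto conjecture]\label{thm:GKW}
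Let $L\in\cC$ be simple. Then $\cI_L$ has a unique right trace whose dimension function $d_L$ satisfies $d_L(L)=1$. Every simple $L'\in\cI_L$ satisfies $\at(L')\leq\at(L)$, and
\[
\at(L')=\at(L)\quad\Longleftrightarrow\quad\cI_{L'}=\cI_L\quad\Longleftrightarrow\quad d_L(L')\neq0.
\]
\end{theorem}

The next theorem ties the tensor product to the linkage principle.

\begin{theorem}\label{thm:block}
Let $L\in\cC$ be simple. Every module $X$ in the block of $L$ is a direct summand of $X\ot L^*\ot L$.
\end{theorem}

\begin{corollary}\label{cor:main}
Simple $u_\fq$-modules in the same block have the same degree of atypicality and generate the same tensor ideal. Hence they have the same support variety and the same complexity. Every simple module in the principal block has non-zero quantum dimension.
\end{corollary}

We do not obtain a closed formula for the number $r$. We also treat only highest weights of finite order, which is no restriction for $u_\fq$.

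\subsection{Sketch of the proof}

The category $\cC$ has a twist. The logarithm $N$ of its unipotent part gives every module a monodromy filtration $M_\bullet$. The basic identity of the paper is the following one. Let $L,L'$ be simple, let $Y$ be a tensor product of simple modules, and let $f:L\ot Y\to L'$ and $g:L\to L'\ot Y^*$ be non-zero morphisms which correspond by adjunction. Then
\begin{equation}\label{eq:intro}
\at(L)+\min\{j\mid f(M_j)\neq0\}=\at(L')+\max\{j\mid g(L)\subset M_{-j}\}.
\end{equation}
The minimum vanishes if $f$ splits, and $g$ splits if the maximum vanishes. Theorems \ref{thm:KW} and \ref{thm:GKW} follow from this.

To prove these facts we bring Hodge theory into $\cC$. We tensor a module with many copies of an auxiliary simple module and with one generic Verma module, and we take singular vectors. The result is a representation of a pure braid group. We show that it is irreducible if we start from a tensor product of simple modules, and that the construction is fully faithful. By a theorem of Schechtman and Varchenko, the irreducible representations so obtained come from polarized variations of Hodge structure. Letting points collide, we recover the original module, and $M_\bullet$ becomes the weight filtration of a limit mixed Hodge structure. The polarization produces the splittings. The identity \eqref{eq:intro} comes from the Cattani--Kaplan theorem for two nested collisions.

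\subsection{Relations with other works in the literature}

For Lusztig's small quantum group at a root of unity of order larger than the Coxeter number, Drupieski, Nakano and Parshall \cite{DNP} computed the support varieties of the simple modules. They used Lusztig's character formula and the positivity of Kazhdan--Lusztig polynomials. In that case Theorem \ref{thm:KW} and the statement on supports in Corollary \ref{cor:main} are essentially contained in their work. For general $\fq$, Theorem \ref{thm:KW} can be checked from the characters in \cite{V} when $\at(L)\leq1$. The simple modules of type $\mathfrak{ufo}(7)$ were described in \cite{AAMR}. We know of no earlier result for arbitrary $\fq$ and higher atypicality.

The link between quantum groups and local systems on configuration spaces is due to Schechtman and Varchenko \cite{SV,Va}; see also \cite{BFS,KS}. The use of monodromy filtrations to obtain semisimplicity in representation theory goes back to Gabber and to Beilinson--Bernstein \cite{BB}. Belkale and Fakhruddin \cite{BF} recently used limit mixed Hodge structures to study the weights of Knizhnik--Zamolodchikov local systems and their conjectural relation with quantum groups. Our limit in \S\ref{subsec:limit} is a form of the asymptotics of fusion operators \cite{EV}. The use of Hopf links in \S\ref{subsec:dimension} follows \cite{GPT}, and the lower bound for Loewy lengths in \S\ref{subsec:projectives} is an argument of Andersen and Kaneda \cite{AK}.

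\subsection{Organization}
Sections \ref{sec:conventions} and \ref{sec:modules} fix notation and list what we need from \cite{V}. Section \ref{sec:atypicality} contains the properties of atypicality which can be proved algebraically. We construct the braid group representations in Section \ref{sec:braids} and apply Hodge theory to them in Section \ref{sec:hodge}. The main results are proved in Section \ref{sec:KW}.

\section{Conventions}\label{sec:conventions}

We work over $\CC$. We put $\tq(\lambda,\mu)=\fq(\lambda,\mu)\fq(\mu,\lambda)$ and $\hgt(\sum m_i\alpha_i)=\sum m_i$. For a character $x$ of $\Z^\I$, we evaluate the Hilbert series of $\BV_\fq$ at $x$:
\[
H(x)=\prod_{\beta\in\Delta_+^\fq}\bigl(1+x(\beta)+\dots+x(\beta)^{b(\beta)-1}\bigr).
\]
Inspecting each factor, we see that the term of lowest order of $H(xe^\xi)$, as a function of $\xi\in\Hom(\Z^\I,\CC)$, is a non-zero rational multiple of
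\begin{equation}\label{eq:leading}
D(x)^{-1}\prod_{\beta\in\Delta_+^\fq\text{ atypical for }x}\xi(\beta).
\end{equation}

The \emph{monodromy filtration} of a nilpotent endomorphism $N$ is the unique finite increasing filtration $M_\bullet$ such that $NM_j\subset M_{j-2}$ and $N^j:\gr_j\to\gr_{-j}$ is invertible for $j\geq0$. It is compatible with direct sums, with exact functors, and with morphisms commuting with $N$. It satisfies $\Ker N\subset M_0$. On the dual of a vector space, its $j$-th term is $(M_{-j-1})^\perp$. The largest $j$ with $\gr_j\neq0$ is the largest $j$ with $N^j\neq0$.

We write $\Conf_n(\CC)$ for the space of $n$ distinct ordered points of $\CC$, and $\PB_n$ for its fundamental group, the pure braid group.

\section{Weight modules over small quantum groups}\label{sec:modules}

\subsection{The category}\label{subsec:category}

Let $U_\fq=U^-U^0U^+$ be the Hopf algebra of \cite{H}, see \cite[\S4]{V}. It has $u_\fq$ as a Hopf quotient. Its generators $E_i,F_i,K_i^{\pm1},L_i^{\pm1}$ satisfy $[E_i,F_j]=\delta_{ij}(K_i-L_i)$ and
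\[
\Delta(E_i)=E_i\ot1+K_i\ot E_i,\qquad\Delta(F_i)=1\ot F_i+F_i\ot L_i.
\]
For $u\in U^-$ write $[E_i,u]=\partial_i(u)K_i-\partial_i'(u)L_i$. Since $U^-$ is a Nichols algebra,
\begin{equation}\label{eq:nichols}
\textstyle\bigcap_i\Ker\partial_i=\CC1.
\end{equation}

Given a character $\pi$ of $U^0$, we may adjoin a free generator $\omega_\pi$ to $\Z^\I$. We extend $\fq$, $\rho$ and $\hgt$ by
\begin{gather*}
\fq(\alpha,\omega_\pi)=\pi(K_\alpha),\qquad\fq(\omega_\pi,\alpha)=\pi(L_\alpha)^{-1}\qquad(\alpha\in\Z^\I),\\
\fq(\omega_\pi,\omega_{\pi'})=\rho(\omega_\pi)=1,\qquad\hgt\omega_\pi=0.
\end{gather*}
Let $\Lambda$ be the group obtained by adjoining $\omega_\pi$ for every $\pi$ of finite order. All values of $\fq$ and $\rho$ on $\Lambda$ are roots of unity.

\begin{definition}
$\cC$ is the category of finite-dimensional $\Lambda$-graded $U_\fq$-modules $X$ such that $K_\alpha$ and $L_\alpha$ act on $X_\lambda$ by $\fq(\alpha,\lambda)$ and $\fq(\lambda,\alpha)^{-1}$.
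\end{definition}

The modules with weights in a fixed coset of $\Z^\I$ form one of the categories studied in \cite{V}, and $\cC$ is their direct sum. We write $Z(\lambda)$ and $L(\lambda)$ for the Verma module and the simple module of highest weight $\lambda$. Thus $L(\omega_\pi)$ is a graded lift of $L(\pi)$. We put
\[
x_\lambda(\mu)=\rho(\mu)\tq(\mu,\lambda),\qquad\at(\lambda)=\at(L(\lambda))=\at(x_\lambda).
\]
On two occasions we adjoin one more generator, for a character with values in a discrete valuation ring. The formulas of \S\ref{subsec:braiding} remain valid over that ring, and \S\ref{subsec:verma} remains valid over its field of fractions.

\subsection{The braiding}\label{subsec:braiding}

The category $\cC$ is rigid and braided, being a category of Yetter--Drinfeld modules; see \cite{HS}. For $v\in X_\lambda$ and $w\in Y_\mu$,
\begin{equation}\label{eq:braiding}
c_{X,Y}(v\ot w)=\fq(\mu,\lambda)^{-1}\sum_{\beta\geq0}\Theta_\beta(w\ot v),\qquad\Theta_\beta\in U^-_{-\beta}\ot U^+_\beta,
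\end{equation}
where $\Theta_0=1$ and $\Theta_{\alpha_i}=-F_i\ot E_i$. We abbreviate $c^2_{X,Y}=c_{Y,X}c_{X,Y}$.

The operator acting on $X_\lambda$ by $\rho(\lambda)^{-1}$ implements the square of the antipode, and makes $\cC$ pivotal. We write $\ptr_Y:\End(X\ot Y)\to\End(X)$ for the right partial trace. The right dimension of $L(\lambda)$ is $\rho(\lambda)^{-1}\qdim L(\lambda)$.

The \emph{twist} $\theta_X=\ptr_X(c_{X,X})$ is a natural automorphism, and $\theta_{X\ot Y}=c^2_{X,Y}(\theta_X\ot\theta_Y)$. For fixed $Y$, the \emph{open Hopf link} $\Omega_Y=\ptr_Y(c^2_{X,Y})$ is a natural endomorphism of $X$. By \eqref{eq:braiding}, they act on a module of highest weight $\lambda$ by the scalars
\begin{equation}\label{eq:scalars}
\theta=\rho(\lambda)^{-1}\fq(\lambda,\lambda)^{-1},\qquad
\Omega_Y=\sum_\mu x_\lambda(\mu)^{-1}\dim Y_\mu.
\end{equation}
In particular $\Omega_{Z(\omega)}$ acts on it by $x_\lambda(\omega)^{-1}H(x_\lambda)$.

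\begin{definition}
For $X\in\cC$, let $N_X$ be the logarithm of the unipotent part of $\theta_X$. We denote its monodromy filtration by $M_\bullet X$, and the layers by $\gr_jX$.
\end{definition}

The endomorphism $N_X$ is natural in $X$ and vanishes on simple modules. On a tensor product of simple modules, $\theta$ is a scalar multiple of the full twist in the pure braid group.

\subsection{Verma modules}\label{subsec:verma}

We use the following results of \cite{V}.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V:proj} There are enough projectives, and they have filtrations by Verma modules [\S5].
\item\label{V:block} The blocks are the classes of the equivalence relation generated by $\lambda\sim\lambda-n\beta$, where $\beta\in\Delta_+^\fq$, $0<n<b(\beta)$ and $x_\lambda(\beta)=q_\beta^n$. If $\lambda$ is \emph{typical}, that is $\at(\lambda)=0$, then $Z(\lambda)$ is simple and projective [\S8].
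\item\label{V:chain} There is a chain of morphisms $Z(\lambda)=Z^0\to Z^1\to\dots\to Z^k$ between modules with simple socle, whose composite is non-zero, and of which exactly $\at(\lambda)$ are not injective [\S6.2, \S7.4 and the proof of Theorem 8.2].
\item\label{V:quot} For $i\in\I$, the module $Z(0)$ has a quotient with character $\prod_{\beta\in\Delta_+^\fq\setminus\{\alpha_i\}}(1+e^{-\beta}+\dots+e^{(1-b(\beta))\beta})$ [\S7.2].
\item\label{V:groupoid} Every $\beta\in\Delta_+^\fq$ equals $w\alpha_i$ for a morphism $w:\fp\to\fq$ of the Weyl groupoid. Here $\fp(\alpha,\alpha')=\fq(w\alpha,w\alpha')$ and $w\Delta^\fp=\Delta^\fq$. Moreover $\rho(\beta)=q_\beta\,\tq(\beta,\kappa)^{-1}$, where $\kappa=\sum(b(\gamma)-1)\gamma$ and the sum runs over the $\gamma\in\Delta_+^\fq$ with $w^{-1}\gamma<0$ [\S3 and the proof of Lemma 4.9].
\end{enumerate}

\section{Atypicality}\label{sec:atypicality}

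\subsection{Atypicality and linkage}

\begin{proposition}\label{prop:invariance}
The number $\at(\lambda)$ and the class of $\rho(\lambda)^{-1}D(x_\lambda)$ in $\CC^\times/\Q^\times$ depend only on the block of $L(\lambda)$.
\end{proposition}

\begin{proof}
By \ref{V:block} we must compare a character $x$ with $x'=x\,\tq(\beta,-)^{-n}$, assuming that $y:=x(\beta)=q_\beta^n\neq1$. Since $x'(\beta)=y^{-1}$, the root $\beta$ is atypical for both.

Suppose first that $\beta=\alpha_i$. Let $H_i$ be the product of the factors of $H$ other than that of $\alpha_i$. By \ref{V:quot}, $H_i(x)=\sum_\gamma x(\gamma)\dim X_{-\gamma}$ for some $X\in\cC$. Restrict $X$ to the subalgebra generated by $U^0$, $E_i$ and $F_i$. A composition factor has weights $-\gamma,\dots,-\gamma-(m-1)\alpha_i$, where either $m=b(\alpha_i)$ or $\tq(\alpha_i,\gamma)=q_{ii}^{1-m}$. It contributes
\[
x(\gamma)(1+y+\dots+y^{m-1})\qquad\text{and}\qquad x'(\gamma)(1+y^{-1}+\dots+y^{1-m})
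\]
to $H_i(x)$ and $H_i(x')$, respectively. In the first case both numbers vanish. In the second they are equal, because $x'(\gamma)=x(\gamma)y^{m-1}$. The same argument gives $H_i(xe^\xi)=H_i(x'e^\xi)$ whenever $\xi(\alpha_i)=0$. No positive root other than $\alpha_i$ vanishes on this hyperplane. Comparing the terms of lowest order as in \eqref{eq:leading}, we obtain
\[
\at(x')=\at(x)\qquad\text{and}\qquad D(x')\in\Q^\times y^{-1}D(x).
\]

In general, write $\beta=w\alpha_i$ as in \ref{V:groupoid} and apply the above to $\fp$ and $x\circ w$. Changing the sign of a root $\gamma$ does not affect its atypicality, and multiplies its factor in $D$ by $\pm x(\gamma)^{b(\gamma)-1}$. So $\at(x')=\at(x)$, and modulo $\Q^\times$ we have
\[
\frac{D(x')}{D(x)}\equiv y^{-1}\frac{x(\kappa)}{x'(\kappa)}=q_\beta^{-n}\,\tq(\beta,\kappa)^n=\rho(-n\beta).\qedhere
\]
\end{proof}

\subsection{A deformation}\label{subsec:deformation}

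Let $\cO=\CC[[h]]$ and $\KK=\CC((h))$. Adjoin to $\Lambda$ the generator $\eta$ attached to the character $K_i\mapsto e^h$, $L_i\mapsto1$. Then $x_{\eta+\nu}(\beta)=x_\nu(\beta)e^{h\hgt\beta}$ for $\nu\in\Lambda$. Hence $H(x_{\eta+\nu})$ has order $\at(\nu)$ in $h$, and $\eta+\nu$ is typical over $\KK$.

A \emph{deformed module} is a weight module $X_\cO$, free of finite rank over $\cO$, with weights in $\eta+\lambda+\Z^\I$ for some $\lambda\in\Lambda$. Its reduction modulo $h$ is an object of $\cC$, once we drop $\eta$ from the weights. By \ref{V:block}, $X_\KK$ is a direct sum of Verma modules $Z_\KK(\eta+\nu)$. Let $e_\nu$ be the projections onto the isotypic components.

Every indecomposable projective $P$ lifts to a projective deformed module $P_\cO$. Indeed, $P$ is a summand of some $U_\fq\ot_{U^0}\CC_\lambda$. This module and its endomorphisms lift, and so do idempotents. By \ref{V:proj} and a comparison of characters, the $\nu$ which occur in $P_\KK$ lie in the block of $P$.

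We will use the linear independence of characters in the following form.
\begin{equation}\label{eq:fourier}
\parbox{0.82\textwidth}{On a finite subset of a coset of $\Z^\I$, the functions $\nu\mapsto\tq(\omega_\pi,\nu)^{-1}$, with $\pi$ of finite order, span all complex functions.}
\end{equation}

\begin{lemma}\label{le:upper}
Let $P$ be an indecomposable projective in a block of atypicality $d$. Then $N_P^{d+1}=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:scalars}, the endomorphism $\Omega_{Z(\omega_\pi)}$ of $P_\cO$ equals $\sum_\nu\tq(\omega_\pi,\nu)^{-1}H(x_{\eta+\nu})e_\nu$. By \eqref{eq:fourier} and Proposition \ref{prop:invariance}, each $h^de_\nu$ therefore preserves $P_\cO$.

Let $k$ be sufficiently divisible. Then $\theta^k$ is unipotent modulo $h$, so $\frac1k\log\theta^k$ converges to an endomorphism $N_\cO$ of $P_\cO$ which lifts $N_P$. By \eqref{eq:scalars}, $N_\cO=-h\sum_\nu\hgt(\nu)e_\nu$. Thus $N_\cO^{d+1}\in h\End(P_\cO)$.
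\end{proof}

\subsection{Quantum dimensions}\label{subsec:dimension}

\begin{proposition}\label{prop:dimension}
If $\at(\lambda)=\df(\fq)$, then $\qdim L(\lambda)\in\Q\,D(x_\lambda)/D(\rho)$.
\end{proposition}

\begin{proof}
Put $L=L(\lambda)$ and $Z=Z_\cO(\eta)$. Let $a_\mu\in\KK$ be the partial trace over $L$ of the projection $e_\mu$ of $Z_\KK\ot L$. For $Y=Z(\omega_\pi)$ we have
\[
c^2_{Z\ot L,Y}=(1\ot c_{Y,L})(c^2_{Z,Y}\ot1)(1\ot c_{L,Y}).
\]
By the cyclicity of the partial trace, $\ptr_L(\Omega_Y|_{Z\ot L})$ is the product of the scalars $\Omega_L|_Y$ and $\Omega_Y|_Z$. By \eqref{eq:scalars}, this reads
\[
\sum_\mu\tq(\omega_\pi,\mu)^{-1}H(x_{\eta+\mu})\,a_\mu
=H(x_\eta)\sum_\mu\tq(\omega_\pi,\mu)^{-1}\rho(\mu)^{-1}\dim L_\mu.
\]
By \eqref{eq:fourier}, the two sums agree term by term.

Let $B$ be the set of highest weights in the block of $L$, and $e=\sum_{\mu\in B}e_\mu$. On each $P_\cO$ the operator $e$ is $0$ or $1$, and $Z\ot L$ is a quotient of a sum of such modules. So $e$ preserves $Z\ot L$ and reduces to the projection of $Z(0)\ot L$ onto the block. Using the surjection $Z(0)\to\one$, we see that $\ptr_L(e)$ reduces to the right dimension of $L$. Therefore
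\[
\rho(\lambda)^{-1}\qdim L=\lim_{h\to0}\ \sum_{\mu\in B}\rho(\mu)^{-1}\frac{H(x_\eta)}{H(x_{\eta+\mu})}\dim L_\mu.
\]
We conclude by \eqref{eq:leading} and Proposition \ref{prop:invariance}.
\end{proof}

The terms of the last sum may cancel each other. The rest of the paper shows, among other things, that they never cancel completely.

\section{Representations of pure braid groups}\label{sec:braids}

\subsection{Pure braids and weight projections}

Let $Y=Y_1\ot\dots\ot Y_n$ with $Y_a\in\cC$. A \emph{multiweight space} is a subspace $(Y_1)_{\mu_1}\ot\dots\ot(Y_n)_{\mu_n}$. An operator is \emph{diagonal} if it acts by a scalar on each of them. Let $\cA\subset\End_\CC(Y)$ be the algebra generated by $\PB_n$ and the diagonal operators. We write $u^{(a)}$ for the action of $u\in U_\fq$ on the $a$-th factor alone.

\begin{lemma}\label{le:hopping}
$E_i^{(a)}F_i^{(b)}\in\cA$ for all $i\in\I$ and $a\neq b$.
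\end{lemma}

\begin{proof}
Let $a<b$. Let $\tau$ move $Y_b$ next to $Y_a$ by the braidings $c_{Y_k,Y_b}$, $a<k<b$, and consider the pure braid $\tau^{-1}c^2_{Y_a,Y_b}\tau$. By \eqref{eq:braiding}, both $\tau$ and $\tau^{-1}$ can only raise the weights of these $Y_k$. Hence the component of this braid which preserves their weights is conjugate, by a diagonal operator, to $c^2$ acting on the factors $a$ and $b$. So this $c^2$ belongs to $\cA$.

Decompose $Y$ into blocks according to the height of the weight of $Y_a$. By \eqref{eq:braiding}, $c^2=T_-T_0T_+$, where $T_0$ is diagonal and invertible, and $T_+$ and $T_-$ are block unitriangular, raising and lowering the weight of $Y_a$ respectively. The factors of such a decomposition are computed by Gaussian elimination, which stays inside any subalgebra containing the block projections. Thus $T_\pm\in\cA$. Their components of degree $\pm\alpha_i$ in $Y_a$ are $E_i^{(a)}F_i^{(b)}$ and $F_i^{(a)}E_i^{(b)}$, up to invertible diagonal factors.
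\end{proof}

We fix a simple module $S=L(\sigma)$ with $\tq(\alpha_i,\sigma)\neq1$ for all $i$. Its highest weight vector $v_\sigma$ satisfies $E_iF_iv_\sigma\neq0$.

\begin{lemma}\label{le:limit simple}
Let $Y=Y_1\ot\dots\ot Y_r\ot S^{\ot m}$, where $r\geq0$ and the $Y_a$ are simple. Let $\lambda$ be the highest weight of $Y$. If $\beta\geq0$ and $\hgt\beta<m$, then $Y_{\lambda-\beta}$ is a simple $\cA$-module.
\end{lemma}

\begin{proof}
Consider a multiweight space in $Y_{\lambda-\beta}$. The \emph{depth} of a factor is the height of its highest weight minus its weight. Call a copy of $S$ \emph{vacant} if it has depth $0$. Since $\hgt\beta<m$, there is a vacant copy $b$. Define the \emph{excess} to be $\hgt\beta$ minus the number of non-vacant copies of $S$.

If the excess is $0$, the space is a line: each $Y_a$ has depth $0$, and each copy of $S$ carries $v_\sigma$ or some $F_iv_\sigma$. The operators of Lemma \ref{le:hopping} move a letter $F_i$ from any copy of $S$ to a vacant one. So they connect any two of these lines.

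If the excess is positive, there is a factor $a$ which is either some $Y_a$ of depth $\geq1$ or a copy of $S$ of depth $\geq2$. The operators $E_i^{(a)}F_i^{(b)}$, $i\in\I$, map our space to spaces of smaller excess. They are jointly injective, because the $a$-th factor is simple. The operators $F_i^{(a)}E_i^{(b)}$ in the opposite direction are jointly surjective, because that factor is generated by its highest weight vector.

A non-zero submodule is the sum of its multiweight spaces. By induction on the excess, it contains a line of excess $0$, and such a line generates $Y_{\lambda-\beta}$.
\end{proof}

Now let $X\in\cC$ have all its weights in one coset of $\Z^\I$. Choose $\gamma_0$ and $m$ such that $\mu-\gamma_0\geq0$ and $\hgt(\mu-\gamma_0)<m$ for all weights $\mu$ of $X$. Put $\gamma=\gamma_0+m\sigma$. We treat $X$ as a single tensor factor of $X\ot S^{\ot m}$.

\begin{lemma}\label{le:limit full}
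Every endomorphism of the $\cA$-module $(X\ot S^{\ot m})_\gamma$ has the form $f\ot1$ with $f\in\End_\cC(X)$.
\end{lemma}

\begin{proof}
This space is $\bigoplus_\mu X_\mu\ot(S^{\ot m})_{\gamma-\mu}$. By Lemma \ref{le:limit simple} with $r=0$, an endomorphism is a sum of maps $f_\mu\ot1$. Suppose that $\mu$ and $\mu+\alpha_i$ are weights of $X$. Acting on one copy of $S$, the elements $F_i$ and $E_i$ give non-zero maps between $(S^{\ot m})_{\gamma-\mu}$ and $(S^{\ot m})_{\gamma-\mu-\alpha_i}$. By Lemma \ref{le:hopping}, $f=\bigoplus f_\mu$ therefore commutes with $E_i$ and $F_i$.
\end{proof}

\subsection{A generic strand}\label{subsec:limit}

The diagonal operators are not braids. We obtain them as limits of braids by adding one strand. If $\omega$ and $\gamma+\omega$ are typical, we define the exact functor
\[
\Psi(X')=\Hom_\cC\bigl(Z(\gamma+\omega),\,X'\ot S^{\ot m}\ot Z(\omega)\bigr).
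\]
The group $\PB_{m+2}$ acts on $\Psi(X')$, naturally in $X'$. If $X'$ is a tensor product of $r$ modules, then $\PB_{r+m+1}$ acts too, and $\PB_{m+2}$ is the subgroup obtained by cabling the first strand.

\begin{proposition}\label{prop:faithful}
Let $X$, $m$ and $\gamma$ be as above. Fix finitely many direct summands of $X$ of the form $Y_1\ot\dots\ot Y_r$ with simple $Y_a$. Then $\omega\in\Lambda$ can be chosen so that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Psi(X')\neq0$ for every non-zero subquotient $X'$ of $X$;
\item $\End_\cC(X)\to\End_{\PB_{m+2}}(\Psi(X))$ is bijective;
\item each $\Psi(Y_1\ot\dots\ot Y_r)$ is an irreducible representation of $\PB_{r+m+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \ref{V:block} and a comparison of characters, $\dim\Psi(X')=\dim(X'\ot S^{\ot m})_\gamma$. This gives (a).

In this proof let $\KK=\CC(s)$, and let $\cO$ be its local ring at $s=0$. We first take $\omega=\omega_\pi$ with $\pi(K_i)=s^{-n_i}$ and $\pi(L_i)=1$. Here the $n_i$ are positive integers, chosen so that $\mu\mapsto\tq(\mu,\omega)$ separates the weights of each of the finitely many modules $A\in\cC$ considered below. All weights in $\omega+\Lambda$ are typical over $\KK$. So $A\ot Z_\KK(\omega)$ is a direct sum of modules $Z_\KK(\mu+\omega)$, with multiplicities $\dim A_\mu$.

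Let $v$ be the highest weight vector of $Z_\KK(\omega)$, and consider the lattice $A\ot\cO U^-v$. The operator $s^{n_i}\Delta(E_i)$ preserves it and reduces modulo $s$ to $K_i\ot\partial_i$. By \eqref{eq:nichols}, the singular vectors of the lattice reduce into $A\ot v$. Those of weight $\mu+\omega$ form a saturated sublattice of rank $\dim A_\mu$, whose reduction is therefore $A_\mu\ot v$. Taking $A=X\ot S^{\ot m}$, we obtain a lattice in $\Psi(X)$ with reduction $(X\ot S^{\ot m})_\gamma$. The braids which do not involve the last strand preserve it and reduce to their usual action.

Next let $A$ be the product of the last $k$ tensor factors preceding $Z_\KK(\omega)$. Let $e_\mu$ be the projection of $A\ot Z_\KK(\omega)$ onto the isotypic component of $Z_\KK(\mu+\omega)$. By \eqref{eq:scalars}, the eigenvalues on that component of the pure braid
\[
c^2_{A,Z(\omega)}=\theta_{A\ot Z(\omega)}(\theta_A\ot\theta_{Z(\omega)})^{-1}
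\]
are constant multiples of $\tq(\mu,\omega)^{-1}$. So $e_\mu$ is a polynomial in this braid, with coefficients in $\KK$. The action of $\Delta(F_i)$ does not depend on $s$, and $A\ot U^-v$ is generated over $U^-$ by $A\ot v$. By Nakayama's lemma, the lattice $A\ot\cO U^-v$ is generated over $U^-$ by its singular vectors. Hence $e_\mu$ preserves it, and the reduction of $e_\mu$ restricts on $A\ot v$ to the projection onto $A_\mu\ot v$.

As $k$ varies, these projections generate all diagonal operators. Thus every element of $\cA$ is the reduction of a $\KK$-linear combination of pure braids preserving the lattice. By Lemma \ref{le:limit full}, the commutant of $\PB_{m+2}$ over $\KK$ has dimension at most $\dim\End_\cC(X)$. By Lemma \ref{le:limit simple} and Nakayama's lemma, $\PB_{r+m+1}$ spans all endomorphisms of $\Psi(Y_1\ot\dots\ot Y_r)$.

These are finitely many lower bounds on ranks of matrices over $\CC(s)$. They persist, together with the typicality of $\omega$ and $\gamma+\omega$, when $s$ is specialized to any root of unity outside a finite set. This proves (c). It also proves (b), since the map in (b) is injective by (a).
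\end{proof}

We also need the version in which all auxiliary strands are on the source side.

\begin{corollary}\label{cor:inner}
Let $X\in\cC$ have all its weights in one coset of $\Z^\I$. There is a projective module $Q$, which is a tensor product of $p$ simple modules, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Hom(Q,X')\neq0$ for every non-zero subquotient $X'$ of $X$;
\item every linear endomorphism of $\Hom(Q,X)$ which commutes with the action of $\PB_p$ on $Q$ is induced by a unique endomorphism of $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Write $T=S^{\ot m}\ot Z(\omega)$ and $Q=Z(\gamma+\omega)\ot T^*$, so that $\Psi(X)=\Hom(Q,X)$. It suffices to show that every element of $\PB_{m+2}$ acts on $\Psi(X)$ by precomposition with a scalar multiple of a pure braid of $Q$.

A braid of the factors of $T$ acts by precomposition with its transpose, which is a braid of the factors of $T^*$. So we only have to treat $c^2_{X,T_1}=\theta_{X\ot T_1}(\theta_X\ot\theta_{T_1})^{-1}$, where $T_1\ot T'$ is any reordering of $T$ with $T_1$ simple. Now $\theta_{T_1}$ is a scalar. By naturality, $\theta_X$ acts as $\theta_Q$, and $\theta_{X\ot T_1}$ acts as $\theta_{Z(\gamma+\omega)\ot T'^*}\ot1$. Both are scalar multiples of full twists.
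\end{proof}

\section{Monodromy filtrations}\label{sec:hodge}

\subsection{Geometric origin}

We say that a complex representation of $\PB_n$ is \emph{of Hodge type} if it is a direct summand of the complexified monodromy of a polarized variation of integral Hodge structure on $\Conf_n(\CC)$. A direct sum of such representations is of Hodge type, because the weights can be made equal by tensoring with constant Hodge structures.

We recall the theorem of Schechtman and Varchenko \cite{SV}, \cite[Chapters 4--8]{Va}. Take a complex symmetric form $(\,,)$ on the free abelian group with basis $\alpha_i$ ($i\in\I$), $\lambda_1,\dots,\lambda_n$. For $\beta=\alpha_{i_1}+\dots+\alpha_{i_k}$, the multivalued function
\[
\prod_{a<b}(z_a-z_b)^{(\lambda_a,\lambda_b)}\prod_{j,a}(t_j-z_a)^{-(\alpha_{i_j},\lambda_a)}\prod_{j<l}(t_j-t_l)^{(\alpha_{i_j},\alpha_{i_l})}
\]
defines a local system of rank one on $\Conf_{n+k}(\CC)$. Take the $l$-th homology of the fibers of $\Conf_{n+k}(\CC)\to\Conf_n(\CC)$ with these coefficients. Let $\mathcal H_l(\beta)$ be its skew-symmetric part under the permutations of variables $t_j$ with equal index $i_j$. This is a representation of $\PB_n$.

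The theorem says that, for a generic form, $\mathcal H_l(\beta)=0$ for $l\neq k$, while $\mathcal H_k(\beta)$ is the $R$-matrix representation on the singular vectors of weight $\sum\lambda_a-\beta$ in $\widetilde Z(\lambda_1)\ot\dots\ot\widetilde Z(\lambda_n)$. Here the $\widetilde Z(\lambda_a)$ are Verma modules over the quantum group without Serre relations attached to the bicharacter $\exp(\pm\pi\sqrt{-1}\,(\,,))$. The sign depends on conventions and plays no role.

\begin{lemma}\label{le:hodge type}
If $Y_1,\dots,Y_n\in\cC$ are simple, every composition factor of the representation of $\PB_n$ on $Y_1\ot\dots\ot Y_n$ is of Hodge type.
\end{lemma}

\begin{proof}
Pull $\fq$ back to the free group above, sending $\lambda_a$ to the highest weight of $Y_a$. Multiplying $\fq$ by an alternating bicharacter is a cocycle twist, and changes the representation only by a diagonal conjugation. Since the values of $\fq$ are roots of unity, we may thus assume that $\fq$ is attached to a rational symmetric form.

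For any form, let $\widetilde Z(\lambda)$ be the free $\CC\langle F_i\rangle$-module on a vector $v_\lambda$. Through $\Delta$, the product $\widetilde Z(\lambda)\ot\widetilde Z(\lambda')$ is a free $\CC\langle F_i\rangle$-module on $v_\lambda\ot\widetilde Z(\lambda')$. So there is a unique $\CC\langle F_i\rangle$-linear map $\widetilde c$ with $\widetilde c(v_\lambda\ot w)=\fq(\mu,\lambda)^{-1}w\ot v_\lambda$ for $w$ of weight $\mu$. Its matrix entries are Laurent polynomials in the values of $\fq$. For a generic form it is the $R$-matrix braiding, so it defines representations of $\PB_n$ for all forms. For our rational form, \eqref{eq:braiding} shows that $Y_1\ot\dots\ot Y_n$ is a quotient of the representation $\widetilde Z=\widetilde Z(\lambda_1)\ot\dots\ot\widetilde Z(\lambda_n)$.

For a generic form, $\widetilde Z$ is freely generated by its singular vectors. Hence, for $g\in\PB_n$,
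\[
\tr\bigl(g\mid\widetilde Z_{\sum\lambda_a-\beta}\bigr)=\sum_{0\leq\beta'\leq\beta}\dim\CC\langle F_i\rangle_{\beta'-\beta}\sum_l(-1)^{l+\hgt\beta'}\tr\bigl(g\mid\mathcal H_l(\beta')\bigr).
\]
The alternating sums can be computed on finite chain complexes, so both sides depend continuously on the form. The identity thus holds for every form. It follows that each of our composition factors occurs in some $\mathcal H_l(\beta')$.

For a rational form the rank one local system has finite monodromy. Then $\mathcal H_l(\beta')$ is a summand of the fiberwise homology of a finite \'etale cover of $\Conf_{n+k}(\CC)$. This homology is a graded-polarizable variation of mixed Hodge structure \cite{Sa}, and its pure layers have semisimple monodromy \cite[4.2.6]{D}.
\end{proof}

\subsection{Nested collisions}

Fix $1\leq p\leq r<n$. Let $G=\PB_p\times\PB_{n-r+1}$ map to $\PB_n$ as follows: the first factor braids the first $p$ strands, and the second treats the first $r$ strands as one cable. On a representation $V$ of $\PB_n$, let $N'$ and $N''$ be the logarithms of the unipotent parts of the full twists on the first $p$ and the first $r$ strands. They commute with each other and with $G$. Let $M'$, $M''$ and $W$ be the monodromy filtrations of $N'$, $N''$ and $N'+N''$. Let $\cE$ be the algebra of endomorphisms of $V$ commuting with $G$ and $N''$. It preserves $W$.

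\begin{lemma}\label{le:hodge}
Let $V$ be of Hodge type.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The representation of $G$ on $\gr^WV$ is semisimple.
\item The filtration induced by $W$ on $\gr_j^{M'}V$ is the monodromy filtration of $N''$, shifted so as to be centered at $j$. The same holds with the primes exchanged.
\item The Jacobson radical of $\cE$ is the kernel of its action on $\gr^WV$.
\item $\dim e\cE e'=\dim e'\cE e$ for all idempotents $e,e'\in\cE$.
\end{enumerate}
\end{lemma}

\begin{proof}
All four statements pass to direct summands. So let $V$ be the monodromy of a variation of Hodge structure with polarization $\langle\,,\rangle$.

Put $\mathcal X=\Conf_p(\CC)\times\Conf_{n-r}(\CC^\times)$, whose fundamental group is $G$. Fix distinct non-zero numbers $b_{p+1},\dots,b_r$. For $(a,y)\in\mathcal X$ consider the configuration
\[
(\epsilon'\epsilon''a_1,\dots,\epsilon'\epsilon''a_p,\ \epsilon''b_{p+1},\dots,\epsilon''b_r,\ y_1,\dots,y_{n-r}).
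\]
This defines a map to $\Conf_n(\CC)$ from the complement of $\{\epsilon'\epsilon''=0\}$ in a Zariski neighborhood of $\mathcal X\times\{0\}$ in $\mathcal X\times\CC^2$. The loops around $\epsilon'=0$ and $\epsilon''=0$ go to the two full twists. We pull back the variation. After extracting roots of $\epsilon'$ and $\epsilon''$, its local monodromies are unipotent.

By the theory of degenerations \cite{Sc,CK,CKS,Ka}, the representation of $G$ on $V$ underlies an admissible, graded-polarizable variation of mixed Hodge structure on $\mathcal X$. Its weight filtration is a shift of $W$. The operators $N'$ and $N''$ are morphisms of type $(-1,-1)$, and $\langle\cdot,(N'+N'')^j\cdot\rangle$ polarizes, up to sign, the primitive part of $\gr_j^W$. Now (a) follows from \cite[4.2.6]{D}. Statement (b) is the theorem of Cattani and Kaplan \cite[Theorem 3.3]{CK}.

By the theorem of the fixed part \cite[Proposition 4.19]{SZ}, $\End_G(V)$ is a mixed Hodge substructure of $\End(V)$. So is $\cE$, which is the kernel of $\operatorname{ad}N''$ in it. The ideal $W_{-1}\cE$ is the kernel of the action on $\gr^WV$, and it is nilpotent. The quotient $\overline\cE=\cE/W_{-1}\cE$ is a Hodge substructure of weight $0$ of $\bigoplus_j\End(\gr_j^WV)$. Hence it is stable under conjugation by the Weil operator $C$.

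Let $f^\dagger$ be the complex conjugate of the adjoint of $f$ for $\langle\,,\rangle$. The algebra $\cE$ is real and stable under adjoints, so $\dagger$ is an antilinear anti-automorphism of $\cE$. The algebra $\overline\cE$ acts faithfully on the sum of the primitive parts. For the positive definite Hodge form there, the adjoint of $f$ is the conjugate of $f^\dagger$ by $C$. Thus $\overline\cE$ is closed under Hermitian adjoints, and so it is semisimple. This proves (c).

The Hermitian adjoint fixes the central idempotents of $\overline\cE$. So does conjugation by $C$, which belongs to a circle of automorphisms. Therefore $\dagger$ preserves each simple factor of $\overline\cE$, and $e^\dagger$ has the same rank as $e$ in each of them. It follows that $e^\dagger$ is conjugate to $e$ in $\cE$. Then $\dim e\cE e'=\dim e'^\dagger\cE e^\dagger=\dim e'\cE e$.
\end{proof}

\subsection{Tensor products of simple modules}

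For $Q,Y\in\cC$, let $W_\bullet(Q\ot Y)$ be the monodromy filtration of $N_Q\ot1+N_{Q\ot Y}$. It is $M_\bullet Y$ if $Q=\one$, and it is $M_\bullet Q$ if $Y=\one$.

\begin{proposition}\label{prop:pure}
Let $Q$, $Y$ and $Y'$ be tensor products of simple modules, and let $p$ be the number of factors of $Q$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The layers $\gr_jY$ are semisimple.
\item Let $P$ be a direct summand of $Q$. The filtration $W_\bullet(P\ot Y)$ induces on $(\gr_jP)\ot Y$ the filtration $M_{\bullet-j}$ of that module. It induces on $\gr_j(P\ot Y)$ the monodromy filtration of $N_P\ot1$, centered at $j$.
\item Let $f:Q\ot Y\to Q\ot Y'$ be a morphism commuting with $\PB_p$. There is a morphism $f':Q\ot Y'\to Q\ot Y$ commuting with $\PB_p$ such that $(ff'f-f)(W_j)\subset W_{j-1}$ for all $j$.
\item If $A$ and $A'$ are direct summands of $Y$ and $Y'$, then $\dim\Hom(A,A')=\dim\Hom(A',A)$.
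\end{enumerate}
\end{proposition}

\begin{proof}
For (a), put $A=\bigoplus_j\gr_jY$. Apply Proposition \ref{prop:faithful} to $X=Y\oplus A\oplus A/\rad A$ and its summand $Y$. Then $\Psi(Y)$ is an irreducible subrepresentation of a tensor product of simple modules, so it is of Hodge type by Lemma \ref{le:hodge type}. Use Lemma \ref{le:hodge}(a), with an inner cluster of one strand and with $r$ the number of factors of $Y$. It shows that $\Psi(A)$ is semisimple over $\PB_{m+2}$. Hence $\Psi(A)\to\Psi(A/\rad A)$ splits. By Proposition \ref{prop:faithful}(b), so does $A\to A/\rad A$, and $A$ is semisimple.

For the other parts we may assume that $Y$ and $Y'$ have weights in the same coset. Inserting factors $\one$, we may assume that both have $r-p$ factors. Apply Proposition \ref{prop:faithful} to $X=(Q\ot Y)\oplus(Q\ot Y')$. As before, $V=\Psi(X)$ is a representation of $\PB_{r+m+1}$ of Hodge type. On it $N'=\Psi(N_Q\ot1)$ and $N''=\Psi(N_X)$. The functor $\Psi$ is exact and kills no non-zero subquotient of $X$, so (b) follows from Lemma \ref{le:hodge}(b).

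By Proposition \ref{prop:faithful}(b), $\cE$ is the algebra of endomorphisms of $X$ commuting with $\PB_p$. Every element $f$ of a semisimple algebra satisfies $ff'f=f$ for some $f'$. So (c) follows from Lemma \ref{le:hodge}(c). Finally, (d) is Lemma \ref{le:hodge}(d) for $Q=\one$.
\end{proof}

\subsection{Projective modules}\label{subsec:projectives}

We can now read the degree of atypicality from the twist.

\begin{proposition}\label{prop:projective}
Let $P$ be the projective cover of a simple module $L$, and $d=\at(L)$. Then $M_dP=P$ and $M_{d-1}P=\rad P$.
\end{proposition}

\begin{proof}
By Corollary \ref{cor:inner}(a), $P$ is a summand of a tensor product of simple modules. So its layers are semisimple. Let $\delta$ be the largest integer with $\gr_\delta P\neq0$. Then $\gr_\delta P=L$, and $\delta\leq d$ by Lemma \ref{le:upper}. It remains to show that $\delta\geq d$.

Let $\nu$ be a maximal weight of $P$, and let $v\neq0$ be a vector of weight $\nu$ in $\Ker N_P\subset M_0P$. By \ref{V:proj}, $P$ is free over $U^-$, and $v$ belongs to a basis. So $v$ generates a copy of $Z(\nu)$ inside $M_0P$. Thus $Z(\nu)$ has Loewy length at most $\delta+1$.

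On the other hand, $\at(\nu)=d$ by Proposition \ref{prop:invariance}. In the chain \ref{V:chain} for $Z(\nu)$, each of the $d$ non-injective maps kills the socle of its source. Hence it maps the $k$-th term of the socle series into the $(k-1)$-th. The composite therefore kills the $d$-th term of the socle series of $Z(\nu)$. As it is non-zero, $Z(\nu)$ has Loewy length at least $d+1$.
\end{proof}

\section{The Kac--Wakimoto conjecture}\label{sec:KW}

\subsection{Atypicality and adjunction}

We first prove \eqref{eq:intro}.

\begin{proposition}\label{prop:identity}
Let $L,L'\in\cC$ be simple and let $Y$ be a tensor product of simple modules. Let $f:L\ot Y\to L'$ be non-zero, and let $g:L\to L'\ot Y^*$ correspond to it by adjunction. Put
\[
j(f)=\min\{j\mid f(M_j(L\ot Y))\neq0\},\qquad j(g)=\max\{j\mid g(L)\subset M_{-j}(L'\ot Y^*)\}.
\]
Then $\at(L)+j(f)=\at(L')+j(g)$.
\end{proposition}

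\begin{proof}
Write $d=\at(L)$ and $d'=\at(L')$. Let $\varpi:P\to L$ be the projective cover, $R=P\ot Y$, and $\widetilde f=f(\varpi\ot1):R\to L'$. We compute in two ways the least integer $k$ with $\widetilde f(W_kR)\neq0$. Both computations use Proposition \ref{prop:pure}(b).

By Proposition \ref{prop:projective}, $L\ot Y$ is the quotient $(\gr_dP)\ot Y$ of $R$. Hence $k=d+j(f)$.

The module $R$ is projective. Let $R'$ be its component in the block of $L'$. By Propositions \ref{prop:invariance} and \ref{prop:projective}, the head of $R'$ is $\gr_{d'}R'$. Its $L'$-isotypic part is $\Hom(R,L')^*\ot L'$. On it, $W$ induces the monodromy filtration of $N_P\ot1$ centered at $d'$, and $\widetilde f$ induces evaluation at $\widetilde f$. Dualizing, $k-d'$ is the largest $j$ such that $\widetilde f$ lies in the term $M_{-j}$ of the monodromy filtration of $N_P\ot1$ on $\Hom(R,L')$.

Now $\Hom(R,L')\simeq\Hom(P,L'\ot Y^*)$, and $\widetilde f$ corresponds to $g\varpi$. By naturality, $N_P$ acts on this space as $N_{L'\ot Y^*}$ does. Since $\Hom(P,-)$ is exact, the term in question is $\Hom(P,M_{-j}(L'\ot Y^*))$. Hence $k=d'+j(g)$.
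\end{proof}

\subsection{Proof of Theorem \ref{thm:GKW}}

The spaces $\Hom(\one,L\ot L^*)$ and $\Hom(L\ot L^*,\one)$ are one-dimensional. Decompose $L\ot L^*$ into indecomposables. By Proposition \ref{prop:pure}(d), the summand which receives a non-zero map from $\one$ is also the one with a non-zero map to $\one$. By \cite[Theorems 3.1.3 and 2.5.1]{GKP2}, this means that $L$ is right ambidextrous, and it implies that $\cI_L$ has a unique right trace with $d_L(L)=1$.

Let $L'\in\cI_L$ be simple. The map $1\ot\ev:X\ot L^*\ot L\to X$ splits when $X=X'\ot L$, and hence for every $X\in\cI_L$. Using the braiding, we get a split surjection $f:L\ot Y\to L'$ with $Y=L^*\ot L'$. Then $f(M_j)=M_jL'$ for all $j$, so $j(f)=0$. Also $j(g)\geq0$, because $g(L)\subset\Ker N$. Proposition \ref{prop:identity} gives
\[
\at(L)=\at(L')+j(g)\geq\at(L').
\]

Suppose that equality holds. Then $g(L)\not\subset M_{-1}$. Proposition \ref{prop:pure}(c), with $Q=\one$, provides $g':L'\ot Y^*\to L$ such that $(gg'g-g)(L)\subset M_{-1}$. So $g'g$ is a non-zero endomorphism of $L$. Therefore $L$ is a summand of $L'\ot Y^*$, and $\cI_{L'}=\cI_L$. Conversely, if the ideals are equal, the inequality holds in both directions.

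The equivalence with $d_L(L')\neq0$ is formal, cf.\ \cite{GKP1}. If $L$ is the image of an idempotent $e$ of $L'\ot X$, then $1=d_L(L)=d_L(L')\ptr_X(e)$, so $d_L(L')\neq0$. In the other direction, write $L'$ as the image of an idempotent $e$ of $L\ot X$. Then $d_L(L')\,\id_L=\ptr_X(e)$, and this endomorphism factors through $L'\ot X^*$. If it is non-zero, then $L\in\cI_{L'}$.\qed

\subsection{Proof of Theorem \ref{thm:block}}

Put $Y=L^*\ot L$. For $A\in\cC$, let $\varepsilon_A=1\ot\ev:A\ot Y\to A$. We may assume that $X$ is indecomposable. Choose indecomposable modules $L=A_0,A_1,\dots,A_k=X$ such that any two consecutive ones are connected by a non-zero morphism, in one direction or the other. Apply Corollary \ref{cor:inner} to $\bigoplus_l\bigl(A_l\oplus(A_l\ot Y)\bigr)$, and let $Q$ be the resulting module.

The morphism $\varepsilon_Q:Q\ot Y\to Q$ commutes with $\PB_p$. By Proposition \ref{prop:pure}(c), there is $\iota:Q\to Q\ot Y$ commuting with $\PB_p$ such that
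\begin{equation}\label{eq:section}
(\varepsilon_Q\iota\varepsilon_Q-\varepsilon_Q)\bigl(W_j(Q\ot Y)\bigr)\subset M_{j-1}Q\qquad\text{for all }j.
\end{equation}
The map $\Hom(Q,A_l)\to\Hom(Q,A_l\ot Y)$ given by $f\mapsto(f\ot1)\iota$ commutes with $\PB_p$. By Corollary \ref{cor:inner}(b), it is induced by a unique morphism $\iota_l:A_l\to A_l\ot Y$. The endomorphism $z_l=\varepsilon_{A_l}\iota_l$ of $A_l$ satisfies
\[
z_lf=f\varepsilon_Q\iota\qquad\text{for all }f\in\Hom(Q,A_l).
\]
By Corollary \ref{cor:inner}(a), the $z_l$ therefore commute with all morphisms between the $A_l$. Each $z_l$ has a single eigenvalue, and so this eigenvalue does not depend on $l$. If it is non-zero, then $z_k$ is invertible and $\varepsilon_X$ splits. It thus suffices to show that $z_0\neq0$.

Choose a non-zero $f:Q\to L$, and let $j$ be least with $f(M_jQ)\neq0$. The induced map $\gr_jQ\to L$ is a split surjection, by Proposition \ref{prop:pure}(a). So Proposition \ref{prop:pure}(b) shows that $f\ot1$ maps $W_j(Q\ot Y)\cap(M_jQ\ot Y)$ onto $M_0(L\ot Y)$. The latter contains the image of $\coev\ot1:L\to L\ot L^*\ot L$, which is a section of $\varepsilon_L$. Hence there is $v\in W_j(Q\ot Y)$ with
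\[
f\varepsilon_Q(v)=\varepsilon_L(f\ot1)(v)\neq0.
\]
Since $f$ kills $M_{j-1}Q$, \eqref{eq:section} gives $z_0f\varepsilon_Q(v)=f\varepsilon_Q\iota\varepsilon_Q(v)=f\varepsilon_Q(v)\neq0$.\qed

\subsection{Proof of Theorem \ref{thm:KW} and Corollary \ref{cor:main}}

Apply Theorem \ref{thm:GKW} to the trivial module. We have $\cI_\one=\cC$ and $\at(\one)=\df(\fq)$, and $d_\one$ is the right dimension. This gives the inequality and the equivalence in Theorem \ref{thm:KW}. The product formula then follows from Proposition \ref{prop:dimension}.

The algebra $u_\fq$ is finite-dimensional and $\Z^\I$-graded. So if two simple $u_\fq$-modules have a non-split extension, suitable graded lifts of them have one too. Such an extension is generated by one homogeneous eigenvector of $u_\fq^0$, and hence belongs to $\cC$; see \cite[\S5.5]{V}. Thus simple modules $L,L'$ in the same block of $u_\fq$ lift to the same block of $\cC$. They have the same degree of atypicality by Proposition \ref{prop:invariance}. By Theorem \ref{thm:block}, $L'$ is a summand of the $u_\fq$-module $L'\ot L^*\ot L$, and the same holds with $L$ and $L'$ exchanged. Support varieties and complexity do not increase under tensor products and direct summands. The last assertion of the corollary follows from Theorem \ref{thm:KW}.\qed

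\subsection{Examples}

We write $x_i=x(\alpha_i)$.

\begin{example}
Let $q_{11}=q_{22}=-1$, and let $q_{12}q_{21}=q$ have order $\ell>2$. This is the example of super type followed in \cite{V}. The positive roots are $\alpha_1$, $\alpha_2$ and $\alpha_1+\alpha_2$. They are atypical when $x_1=-1$, $x_2=-1$ and $x_1x_2\in\{q,\dots,q^{\ell-1}\}$, respectively. Hence $\df(\fq)=2$. The quantum dimension is non-zero exactly when $(x_1,x_2)$ is $(-1,-q^t)$ or $(-q^t,-1)$ for some $t$. At these points $D(x)$ is rational, and so is $\qdim L$.
\end{example}

\begin{example}
Let $\zeta$ have order $12$, and let $q_{11}=\zeta^4$, $q_{22}=\zeta^8$ and $q_{12}q_{21}=\zeta^9$. This matrix is of type $\mathfrak{ufo}(7)$ \cite{AA}. Its five positive roots are atypical under the respective conditions
\[
x_1\in\{\zeta^4,\zeta^8\},\quad x_1^2x_2=-1,\quad x_1x_2\in\{\zeta^3,\zeta^6,\zeta^9\},\quad x_1x_2^2=-1,\quad x_2\in\{\zeta^4,\zeta^8\}.
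\]
The character $\rho=(\zeta^4,\zeta^8)$ satisfies two of them, so $\df(\fq)=2$. In agreement with Theorem \ref{thm:KW}, no three of the conditions are compatible. Exactly $37$ characters $x$ satisfy two of them, and these are the ones for which the quantum dimension is non-zero.
\end{example}

\end{document}
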